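\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\Nm}{{\rm N}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\Hom}{{\rm Hom}}

\title[Multiquadratic fields of bounded exponent]{Multiquadratic number fields
with class group of bounded exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
In this paper we prove unconditionally that the class group of every
multiquadratic field of degree $2^n$, real or imaginary, has an element of
$2$-power order greater than $n^{1/5}/256$. Hence the multiquadratic fields
whose class groups have a given exponent are of bounded degree. We prove a
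similar bound for the abelian extensions of any number field.
\end{abstract}

\maketitle

\section{Introduction}

Since the genus theory of Gauss it has been known that an abelian field with
many ramified primes must have a large class group.
Fr\"ohlich \cite[\S 5]{Froehlich} proves that the Galois group of an abelian
$p$-extension of $\Q$ is generated by three elements if the narrow class number
is prime to $p$, and he bounds the degree of the multiquadratic fields with odd
class number.
Cornell \cite{Cornell} and Cornell and Rosen \cite{CornellRosen} give lower
bounds for the $p$-ranks of the class groups of real cyclotomic fields.
Koymans and Pagano \cite{KP1,KP2} obtain a sharp upper bound for the $2$-rank in
the multiquadratic case, and Liu \cite{Liu} studies the $p$-rank for more
general $p$-extensions.
Yamamura \cite{Yamamura} embeds any given finite abelian group into the class
groups of infinitely many real multiquadratic fields.
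Lower bounds for the exponent are due to Boyd and Kisilevsky \cite{BoydKisi} and
Weinberger \cite{Weinberger} for imaginary quadratic fields, and to Louboutin
and Okazaki \cite{LO} and Amoroso and Dvornicich \cite{AD} for CM fields, under
the generalized Riemann hypothesis.
These bounds come from small split primes, for which see also \cite{FSW}, and
the method fails for real fields because of their units.
Indeed, one expects infinitely many real quadratic fields of class number $1$,
so in the real case one can only hope to bound the degree in terms of the
exponent.
Fr\"ohlich's theorem does this for multiquadratic fields of odd exponent.
To our knowledge the problem has been open for every even exponent, including
the exponent $2$.

We denote by $\Cl(K)$ the class group of a number field $K$, by $\Cl_p(K)$ its
Sylow $p$-subgroup, and by $E(K)$ and $E_p(K)$ the exponents of these groups.
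The $p$-rank of a finite abelian group $X$ is $\dim_{\F_p}X/pX$.
A multiquadratic field is a composite of finitely many quadratic fields.
Our results are the following.

\begin{theorem}
\label{mainquad}
Let $K$ be a real or imaginary multiquadratic field of degree $2^n$. Then
\[E_2(K)>n^{1/5}/256.\]
In particular, the multiquadratic fields with class group of a given exponent
have bounded degree.
\end{theorem}

\begin{theorem}
\label{maingeneral}
Let $p$ be a prime number, $k$ a number field of degree $d$, and $K/k$ a finite
abelian extension whose Galois group has $p$-rank $n$. Then
\[n\leq p^{37}(d+1)^2E_p(k)^7E_p(K)^5.\]
\end{theorem}

\begin{theorem}
\label{mainrank}
Let $p,k,K$ and $n$ be as in Theorem~\ref{maingeneral}, and assume that $n$ is
sufficiently large in terms of $p$ and $k$. Then $\Cl(K)$ has a subgroup
$(\Z/q\Z)^r$, where $q$ is a power of $p$ and
\[q>n^{1/20},\qquad r\geq n^{(\log_pn)/100}.\]
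In particular, every finite abelian $2$-group embeds into the class group of
every multiquadratic field of sufficiently large degree.
\end{theorem}

\begin{theorem}
\label{mainthree}
If $K$ is an abelian number field, then $\Gal(K/\Q)$ has a subgroup generated by
three elements whose index is bounded in terms of $E(K)$ alone.
\end{theorem}

\begin{remark}
{\rm
Theorem~\ref{maingeneral} applies to the maximal real subfield $K$ of the $m$-th
cyclotomic field. If $m$ has $t\geq1$ odd prime divisors, it gives
$E_2(K)>(t-1)^{1/5}/256$.
}
\end{remark}

\begin{remark}
{\rm
We have not optimized the constants, and Theorem~\ref{mainquad} has no content
for $n<2^{40}$. We do not know the true order of growth of the least possible
value of $E_2(K)$, and we do not claim that $1/5$ is best possible.
}
\end{remark}

\section{Characters congruent to the trivial character}

From now on $p$ is a fixed prime number. Let $\zeta$ be a primitive $p$-th root
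of unity, and put $\OO=\Z_p[\zeta]$ and $\pi=\zeta-1$, so that
$\pi^{p-1}\OO=p\OO$. For a finite group $B$ we write $I_B$ for the kernel of the
augmentation $\varepsilon\colon\Z_p[B]\to\Z_p$. A character
$\psi\colon B\to\langle\zeta\rangle$ is extended to a ring homomorphism
$\Z_p[B]\to\OO$.

The next lemma is a form of Chevalley's theorem modulo prime powers
(cf.\ Schanuel \cite{Schanuel}). We prove it by the group ring argument of Olson
\cite{Olson}.

\begin{lemma}
\label{character}
Let $B\simeq(\Z/p\Z)^t$, let $q$ be a power of $p$, and let
$f_1,\dots,f_\mu\in I_B$ with $\mu\geq1$. If $t\geq(p-1)^2\mu q$, then $B$ has a
nontrivial character $\psi$ such that $\psi(f_l)\in q\OO$ for all $l$.
\end{lemma}

\begin{proof}
Take a basis $g_1,\dots,g_t$ of $B$. For $y\in\{0,1\}^t$ define $\psi_y$ by
$\psi_y(g_i)=\zeta^{y_i}$, and let $P(y)$ be the image of
$(\psi_y(f_1),\dots,\psi_y(f_\mu))$ in the additive group $Q=(\OO/q\OO)^\mu$.
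We have
\[\psi_y(g_1^{a_1}\cdots g_t^{a_t})=\prod_{i=1}^t\bigl(1+(\zeta^{a_i}-1)y_i\bigr).\]
Since $P(0)=0$, it follows that $P(y)=\sum_Sc_Sy_S$ with $c_S\in\pi^{|S|}Q$.
Here $S$ runs over the nonempty subsets of $\{1,\dots,t\}$, and
$y_S=\prod_{i\in S}y_i$.

Let $[x]$ denote the element of the group ring $\F_p[Q]$ given by $x\in Q$, and
let $J$ be the augmentation ideal of this ring. The ring is a quotient of a
polynomial ring in $(p-1)\mu$ variables by their $q$-th powers, and the variables
generate $J$. Hence $J^{(p-1)\mu q}=0$. For $v=\lfloor|S|/(p-1)\rfloor$ we have
$c_S\in p^vQ$, and therefore
\begin{equation}
\label{depth}
[c_S]-1\in J^{p^v},\qquad p^v\geq v+1>|S|/(p-1).
\end{equation}
Expanding $[P(y)]=\prod_S\bigl(1+([c_S]-1)y_S\bigr)$ we obtain
\[\sum_{y\in\{0,1\}^t}(-1)^{y_1+\dots+y_t}[P(y)]
=(-1)^t\sum_{\mathcal S}\prod_{S\in\mathcal S}([c_S]-1),\]
where $\mathcal S$ runs over the families of nonempty sets with union
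$\{1,\dots,t\}$. By \eqref{depth} each product on the right lies in $J^j$ for
some $j>t/(p-1)$, so it vanishes. Thus the coefficient of $[0]$ on the left is
zero. As $y=0$ contributes $1$ to this coefficient, there is some $y\neq0$ with
$P(y)=0$. We take $\psi=\psi_y$.
\end{proof}

\section{Pro-$p$ groups with few relations}

In this section we prove the group theoretic form of
Theorem~\ref{maingeneral}.

\begin{theorem}
\label{grouptheorem}
Let $\Gamma$ be a pro-$p$ group which has a presentation with $b$ generators and
at most $b+c$ relations, where $c\geq0$. Let $N$ be an open normal subgroup with
$\Gamma/N\simeq(\Z/p\Z)^n$. Let $e$ and $e_0$ be powers of $p$ which annihilate
$N^{\ab}$ and $\Gamma^{\ab}$, respectively. Then
\[n<(p-1)^2p^{13}(c+1)^2e_0^2e^5.\]
\end{theorem}

Put $G=\Gamma/N$. After adding trivial relations we may assume that there are
exactly $b+c$ of them. Let $F\to\Gamma$ be the presentation, with $F$ free pro-$p$
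of rank $b$, and let $F_N$ be the preimage of $N$. There is a standard exact
sequence (cf.\ \cite[Chapter V, \S 6]{NSW})
\[0\to F_N^{\ab}\to\Z_p[G]^b\to\Z_p[G]\to\Z_p\to0.\]
The classes of the relations in $F_N^{\ab}$ therefore define a complex
\[C\colon\qquad C_2=\Z_p[G]^{b+c}\xrightarrow{\ \partial_2\ }
C_1=\Z_p[G]^b\xrightarrow{\ \partial_1\ }C_0=\Z_p[G]\]
with $H_0(C)=\Z_p$ and $H_1(C)=N^{\ab}$. The cokernel of the induced map
$(C_2)_G\to(C_1)_G$ of coinvariants is $\Gamma^{\ab}$.

Let us fix a decomposition $G=A\times B$. For a nontrivial character $\psi$ of
$B$ let $\OO_\psi$ be the ring $\OO$ with $B$ acting through $\psi$. We consider
the following complexes of $\Z_p[A]$-modules:
\[C'=C\otimes_{\Z_p[B]}\Z_p,\qquad C^I=C\otimes_{\Z_p[B]}I_B,\qquad
C^\psi=C\otimes_{\Z_p[B]}\OO_\psi.\]
The terms of $C'$ are free over $\Z_p[A]$, and those of $C^\psi$ are free over
$\OO[A]$. The standard bases give identifications of modules
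\[C_i=C_i'\otimes_{\Z_p}\Z_p[B],\qquad C_i^\psi=C_i'\otimes_{\Z_p}\OO.\]
Under them the natural maps of complexes $C\to C'$ and $C\to C^\psi$ become
$\rho=1\otimes\varepsilon$ and $1\otimes\psi$. The kernel of $\rho$ is $C^I$.
Let $U,U'$ and $U^\psi$ denote the kernels of $\partial_2$ in $C,C'$ and
$C^\psi$, respectively. These lattices play the role of unit groups.

\begin{lemma}
\label{homology}
We have $H_0(C')=\Z_p$. The groups $H_0(C^I)$ and $H_0(C^\psi)$ are annihilated
by $p$. The groups $H_1(C'),H_1(C^I)$ and $H_1(C^\psi)$ are annihilated by $pe$.
\end{lemma}

\begin{proof}
Let $W$ be a $\Z_p[B]$-module, and take all tensor products over $\Z_p[B]$.
Right exactness gives $H_0(C\otimes W)=H_0(B,W)$. Let $Y$ be the cokernel of
$\partial_2$ and $D$ the image of $\partial_1$. Then $H_1(C\otimes W)$ is the
kernel of the composite
\[Y\otimes W\to D\otimes W\to C_0\otimes W.\]
The first map is surjective, and its kernel is a quotient of $N^{\ab}\otimes W$.
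The kernel of the second map is $H_1(B,W)$. Hence we have an exact sequence
\[N^{\ab}\otimes W\to H_1(C\otimes W)\to H_1(B,W)\to0.\]
The groups $H_0(B,I_B)\simeq H_1(B,\Z_p)\simeq B$ and
$H_1(B,I_B)\simeq H_2(B,\Z_p)\simeq\bigwedge^2B$ are annihilated by $p$. On
$H_i(B,\OO_\psi)$ an element $g\in B$ acts both as $1$ and as $\psi(g)$. So these
groups are annihilated by $\pi$, and hence by $p$.
\end{proof}

\begin{lemma}
\label{section}
There exists a $\Z_p[A]$-linear map $s\colon U'\to U$ such that $\rho s$ is the
multiplication by $p^2e$.
\end{lemma}

\begin{proof}
All maps in this proof are $\Z_p[A]$-linear, and all differentials are written
$\partial$. Let $\iota\colon C_i'\to C_i$ be the section $x\mapsto x\otimes1$ of
$\rho$. The map $\partial\iota-\iota\partial$ sends $C_1'$ into $C_0^I$. Since
$C_1'$ is free and $pH_0(C^I)=0$, there is a map $h_1\colon C_1'\to C_1^I$ with
$\partial h_1=p(\partial\iota-\iota\partial)$. Then $f_1=p\iota-h_1$ satisfies
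\[\partial f_1=p\iota\partial,\qquad\rho f_1=p.\]
These equations show that $p\partial\iota-f_1\partial$ sends $C_2'$ into the
cycles of $C_1^I$. Since $C_2'$ is free and $peH_1(C^I)=0$, there is a map
$h_2\colon C_2'\to C_2^I$ with $\partial h_2=pe(p\partial\iota-f_1\partial)$.
Then $f_2=p^2e\iota-h_2$ satisfies
\[\partial f_2=pef_1\partial,\qquad\rho f_2=p^2e.\]
Thus $f_2(U')\subseteq U$, and we let $s$ be the restriction of $f_2$.
\end{proof}

\begin{lemma}
\label{lattices}
Let $\psi$ be a nontrivial character of $B$, and put $V=U'\otimes_{\Z_p}\OO$.
\begin{itemize}
\item[(1)]
$H^1(A,V)$ is annihilated by $e_0$.
\item[(2)]
The Tate cohomology group $\widehat H^0(A,U^\psi)$ is annihilated by $p^2e$.
\item[(3)]
As a representation of $A$ over $\Q_p(\zeta)$, the space $U^\psi[1/p]$ is the sum
of $c+1$ copies of the regular representation. It is also isomorphic to the sum
of $V[1/p]$ and the trivial representation of dimension one.
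\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $Y'$ be the cokernel of $\partial_2$ in $C'$. The two middle terms of the
exact sequence $0\to U'\to C_2'\to C_1'\to Y'\to0$ are free. Hence
\[H^1(A,U')\simeq\widehat H^{-1}(A,Y')\subseteq Y'_A=\Gamma^{\ab}.\]
As an $A$-module, $V$ is a direct sum of copies of $U'$.

(2) Let $Y^\psi$ be the cokernel of $\partial_2$ and $D^\psi$ the image of
$\partial_1$ in $C^\psi$. As in (1) we have
$\widehat H^0(A,U^\psi)\simeq\widehat H^{-2}(A,Y^\psi)$. The module $Y^\psi$ is an
extension of $D^\psi$ by $H_1(C^\psi)$, and
$\widehat H^{-2}(A,D^\psi)\simeq\widehat H^{-3}(A,H_0(C^\psi))$.
The assertion now follows from Lemma~\ref{homology}.

(3) After inverting $p$, both $C'\otimes_{\Z_p}\OO$ and $C^\psi$ have as Euler
characteristic $(b+c)-b+1=c+1$ times the regular representation. We compare this
with their homology, using Lemma~\ref{homology}.
\end{proof}

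\begin{proof}[Proof of Theorem~\ref{grouptheorem}]
Suppose that $n\geq(p-1)^2p^{13}(c+1)^2e_0^2e^5$. Put
\[e_1=p^2e,\qquad a=pe_0e_1^2=p^5e_0e^2,\qquad m=(c+1)a-1.\]
Our assumption reads $n\geq(p-1)^2(m+1)^2pe_1$. Since $2m+1\geq a\geq\log_pa$, we
can choose the decomposition $G=A\times B$ in such a way that $|A|=a$ and the
rank of $B$ is at least $(p-1)^2m^2pe_1$. By Lemma~\ref{lattices} (3) the lattice
$U'$ has rank $m$ over $\Z_p$.

We first choose the character. The quotient $C_2'/U'$ is torsion-free, so there
is a $\Z_p$-linear retraction $r\colon C_2'\to U'$. It need not commute with $A$.
With $s$ as in Lemma~\ref{section}, consider the composite
\[U'\xrightarrow{\ s\ }U\subseteq C_2'\otimes_{\Z_p}\Z_p[B]
\xrightarrow{\ r\otimes1\ }U'\otimes_{\Z_p}\Z_p[B].\]
In a basis of $U'$ it is given by an $m\times m$ matrix $T$ over $\Z_p[B]$, and
$\varepsilon(T)=e_11_m$. We apply Lemma~\ref{character} with $q=pe_1$ to the
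$m^2$ entries of $T-e_11_m$. This yields a nontrivial character $\psi$ with
$\psi(T)=e_1\theta$, where $\theta\equiv1_m\pmod p$. In particular $\theta$ is an
automorphism of $V=U'\otimes_{\Z_p}\OO$.

Let $s_\psi\colon V\to U^\psi$ be the $\OO$-linear extension of $(1\otimes\psi)s$.
It commutes with $A$. Let $r_\psi\colon U^\psi\to V$ be the restriction of
$r\otimes1\colon C_2'\otimes_{\Z_p}\OO\to V$. Then we have
\begin{equation}
\label{split}
r_\psi s_\psi=e_1\theta.
\end{equation}
Thus $s_\psi$ is injective. By Lemma~\ref{lattices} (3) the quotient
$U^\psi[1/p]/s_\psi(V[1/p])$ is the trivial representation of dimension one.
Hence there is a surjective $A$-invariant $\OO$-linear form
$\lambda\colon U^\psi\to\OO$ with kernel $U^\psi\cap s_\psi(V[1/p])$. If
$x\in V[1/p]$ and $s_\psi(x)\in U^\psi$, then $e_1\theta x\in V$ by \eqref{split},
and so $e_1x\in V$. This proves
\begin{equation}
\label{saturated}
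e_1\ker\lambda\subseteq s_\psi(V).
\end{equation}

Now take $w\in U^\psi$ with $\lambda(w)=1$. By \eqref{saturated} the cocycle
$g\mapsto e_1(g-1)w$ of $A$ takes its values in $s_\psi(V)\simeq V$. By
Lemma~\ref{lattices} (1) there exists $x\in V$ such that
\[w'=e_0e_1w-s_\psi(x)\]
is fixed by $A$. By Lemma~\ref{lattices} (2) we have
$e_1w'=\sum_{g\in A}gw''$ for some $w''\in U^\psi$. Applying $\lambda$ we get
\[e_0e_1^2=|A|\,\lambda(w'').\]
This is impossible, because $|A|=pe_0e_1^2$ and $\lambda(w'')\in\OO$.
\end{proof}

\begin{remark}
{\rm
The closest earlier argument known to us is that of Browder \cite{Browder}, who
compares the order of a group acting freely on a complex with the exponents of
its cohomology groups. Applied to $C$, his theorem says that $|G|$ divides the
product of the exponents of $H^2(G,N^{\ab})$ and $H^3(G,U)$. This gives no lower
bound for $e$, since the second factor is not under control. The proof above uses
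instead that $U'$ has bounded rank, so that its comparison with $U^\psi$ requires
only a bounded number of congruences.
}
\end{remark}

\section{Presentations of Galois groups and the bound for the exponent}

Let $k$ be a number field of degree $d$, and put $e_0=pE_p(k)$. In this section
and the next, ramification includes the infinite places. Let $L/k$ be a Galois
extension with $G=\Gal(L/k)\simeq(\Z/p\Z)^l$. We denote by $L_\infty$ the maximal
unramified pro-$p$ extension of $L$ and put $\Delta=\Gal(L_\infty/k)$. By class
field theory the $G$-module $\Gal(L_\infty/L)^{\ab}$ is isomorphic to $\Cl_p(L)$.

\begin{lemma}
\label{norms}
\begin{itemize}
\item[(1)]
$\Delta^{\ab}$ is annihilated by $e_0$.
\item[(2)]
If $K/k$ is a finite abelian extension containing $L$, then
\[e_0\Cl_p(L)\subseteq\Nm_{K/L}\Cl_p(K).\]
\item[(3)]
$pe_0\Cl_p(L)\subseteq I_G\Cl_p(L)$.
\end{itemize}
\end{lemma}

\begin{proof}
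(1) The inertia groups in $\Delta$ inject into $G$, so their images in
$\Delta^{\ab}$ generate a subgroup annihilated by $p$. The quotient by this
subgroup is $\Cl_p(k)$.

(2) Let $L^{(1)}$ be the Hilbert $p$-class field of $L$. The cokernel of the norm
map $\Cl_p(K)\to\Cl_p(L)$ is $\Gal(K\cap L^{(1)}/L)$. The field $K\cap L^{(1)}$ is
abelian over $k$ and lies in $L_\infty$. Thus the cokernel is a subquotient of
$\Delta^{\ab}$.

(3) The five-term sequence in homology contains the exact sequence
\[H_2(G,\Z_p)\to\Cl_p(L)/I_G\Cl_p(L)\to\Delta^{\ab},\]
whose first term is annihilated by $p$.
\end{proof}

Let $S$ be a finite set of prime ideals of $k$ whose norms are congruent to $1$
modulo $p$, and let $G_S$ be the Galois group of the maximal pro-$p$ extension of
$k$ unramified outside $S$. For $v\in S$ the Galois group $G_v$ of the maximal
pro-$p$ extension of $k_v$ has two generators $\sigma_v,\tau_v$ and the single
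relation $\sigma_v\tau_v\sigma_v^{-1}=\tau_v^{\Nm v}$. Here $\tau_v$ generates the
inertia group. Let $\beta$ be the dimension over $\F_p$ of
\[\{x\in k^\times\mid(x)\text{ is the $p$-th power of an ideal, }
x\in k_v^{\times p}\text{ for all }v\in S\}/k^{\times p}.\]
Let $(r_1,r_2)$ be the signature of $k$. Put $\delta=1$ if $k$ contains the $p$-th
roots of unity, and $\delta=0$ otherwise.

\begin{theorem}[Shafarevich and Koch {\cite[Chapter 11]{Koch}},
{\cite[Chapter X, \S 7]{NSW}}; see also {\cite{HMR}}]
\label{ShafKoch}
The minimal number of generators of $G_S$ is
\[b=|S|+\beta-(r_1+r_2-1+\delta),\]
and the kernel of $H^2(G_S,\F_p)\to\bigoplus_{v\in S}H^2(G_v,\F_p)$ has dimension
at most $\beta$.
\end{theorem}

The number of relations of $\Delta$ is not controlled by this theorem. We
therefore replace $\Delta$ by a slightly larger group.

\begin{lemma}
\label{cover}
Assume that $L/k$ is unramified at the places above $p$ and at the infinite
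places. Then there exist a pro-$p$ group $\Gamma$ with $b$ generators and at most
$b+d$ relations, for some $b$, and an open normal subgroup $N$ with
$\Gamma/N\simeq G$, such that $\Gamma^{\ab}$ is annihilated by $e_0$ and $N^{\ab}$
is annihilated by $p^3E_p(L)$.
\end{lemma}

\begin{proof}
Let $S$ be the set of primes of $k$ ramified in $L$. Their norms are congruent to
$1$ modulo $p$. Take a minimal presentation $1\to R\to F\to G_S\to1$. We lift the
images of $\sigma_v$ and $\tau_v$ in $G_S$ to $F$ and keep their names. Then
$\omega_v=\sigma_v\tau_v\sigma_v^{-1}\tau_v^{-\Nm v}$ lies in $R$.

Transgression identifies $H^2(G_S,\F_p)$ with the dual of $R/R^p[R,F]$. Since
transgression is functorial, a class which vanishes on $\omega_v$ has trivial
image in $H^2(G_v,\F_p)$. By Theorem~\ref{ShafKoch} the quotient of $R/R^p[R,F]$
by the $\omega_v$ has dimension at most $\beta$. Hence $R$ is generated as a
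closed normal subgroup by the $\omega_v$ and a set $\Omega$ of at most $\beta$
further elements.

We define $\Gamma$ as the quotient of $F$ by the relations $\Omega$ and
\begin{equation}
\label{newrelation}
\sigma_v\tau_v\sigma_v^{-1}=\tau_v^{1+p}\qquad(v\in S).
\end{equation}
The number of relations is at most $|S|+\beta\leq b+r_1+r_2\leq b+d$.
Modulo $\tau_v^p$ the relation \eqref{newrelation} agrees with $\omega_v$. Thus
$\Gamma$ and $G_S$ have the same quotient by the closed normal subgroup generated
by all $\tau_v^p$. The image of $\tau_v$ in $G$ has order $p$, so the conjugates of
the $\tau_v^p$ generate the inertia groups of $G_S$ over $L$. Therefore the common
quotient is $\Delta$.

Let $N$ be the kernel of $\Gamma\to\Delta\to G$. By \eqref{newrelation} the
elements $\tau_v^p$ are commutators in $\Gamma$. Hence
$\Gamma^{\ab}\simeq\Delta^{\ab}$, and Lemma~\ref{norms} (1) applies. The kernel of
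the surjection $N^{\ab}\to\Cl_p(L)$ is generated as a $\Z_p[G]$-module by the
classes of the $\tau_v^p$. Conjugation by $\sigma_v^p\in N$ is trivial on
$N^{\ab}$, while it raises $\tau_v^p$ to the power $(1+p)^p$. The $p$-part of
$(1+p)^p-1$ is $p^2$ for odd $p$ and $8$ for $p=2$. Thus the kernel is annihilated
by $p^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maingeneral}]
Let $L$ be the largest subextension of $K/k$ which has a Galois group of exponent
dividing $p$ and is unramified at the places above $p$ and at the infinite places.
Write $\Gal(L/k)\simeq(\Z/p\Z)^l$. By local class field theory, an inertia group
at a place $v\mid p$ in an abelian extension has $p$-rank at most
$[k_v:\Q_p]+1\leq2[k_v:\Q_p]$. There are at most $d$ real places. Hence
$l\geq n-3d$.

Lemma~\ref{norms} (2) shows that $E_p(L)$ divides $pE_p(k)E_p(K)$. By
Lemma~\ref{cover} we can apply Theorem~\ref{grouptheorem} with
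\[c=d,\qquad e_0=pE_p(k),\qquad e=p^4E_p(k)E_p(K).\]
We obtain
\[n-3d\leq l<(p-1)^2p^{35}(d+1)^2E_p(k)^7E_p(K)^5.\]
Since $p^2-(p-1)^2\geq3$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainquad}]
Theorem~\ref{maingeneral} with $p=2$ and $k=\Q$ gives $n\leq2^{39}E_2(K)^5$.
\end{proof}

\section{Many classes of large order}

To prove Theorem~\ref{mainrank} we show that a module of small rank becomes
nearly trivial on a suitable quotient of the Galois group. We then apply
Theorem~\ref{maingeneral} to the corresponding subfield.

\begin{lemma}
\label{smallrank}
Let $G\simeq(\Z/p\Z)^n$, and let $M$ be a finite $\Z_p[G]$-module of $p$-rank $r$.
Let $h$ and $l$ be positive integers with $hl\leq n$ and $r<(n/(hl))^h$. Then $G$
has a subgroup $H$ with $G/H\simeq(\Z/p\Z)^l$ such that $p^{h-1}I_G$ annihilates
the module $M_H$ of coinvariants.
\end{lemma}

\begin{proof}
Put $I=I_G$. Since $I/I^2\simeq G$, we have $p^{h-1}I\subseteq I^h$. So it is
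enough to find $H$ with $I^hM_H=0$. Suppose that there is no such $H$.

Take a basis $g_1,\dots,g_n$ of $G$. For a subset $T$ of $\{1,\dots,n\}$ with $h$
elements put $x_T=\prod_{i\in T}(g_i-1)$, and fix a total order on these subsets.
If $\varphi\in\Hom(I^hM,\F_p)$ does not vanish on all $x_TM$, we call the largest
$T$ with $\varphi(x_TM)\neq0$ the leading set of $\varphi$. Homomorphisms with
distinct leading sets are linearly independent, and $\Hom(I^hM,\F_p)$ has dimension
at most $r$. Hence at most $r$ sets occur as leading sets.

Let $X$ be a subset of $\{1,\dots,n\}$ with $hl$ elements, and split it into $l$
blocks of size $h$. Let $\gamma_1,\dots,\gamma_l$ be a basis of $(\Z/p\Z)^l$. We
map $g_i$ to $\gamma_u$ if $i$ lies in the $u$-th block, and to the identity if
$i\notin X$. Let $H$ be the kernel of this homomorphism. Every product of $h$
factors $\gamma_u-1$, repetitions allowed, is the image of some $x_T$ with
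$T\subseteq X$. Thus $I^hM_H$ is the sum of the $x_TM_H$ with $T\subseteq X$,
whereas $x_TM_H=0$ for all other $T$. By assumption there is a nonzero
homomorphism $I^hM_H\to\F_p$. Its pullback to $I^hM$ has a leading set contained
in $X$.

Hence every $X$ contains a leading set. A given $T$ is contained in a proportion
$\binom{hl}{h}/\binom{n}{h}\leq(hl/n)^h$ of the sets $X$. Therefore
$r(hl/n)^h\geq1$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainrank}]
Let $L$ be the subextension of $K/k$ with $G=\Gal(L/k)\simeq(\Z/p\Z)^n$. Put
\[h=\lfloor(\log_pn)/20\rfloor,\qquad\kappa=p^{47}(d+1)^2E_p(k)^{17},\qquad
l=\kappa p^{10h}+1.\]
Since $p^{10h}\leq n^{1/2}$, for large $n$ we have $h\geq1$ and $hl\leq n^{2/3}$.
Let $r$ be the $p$-rank of $p^h\Cl_p(K)$, and suppose that $r<n^{h/3}$. Then
Lemma~\ref{smallrank} applies to $M=\Nm_{K/L}(p^h\Cl_p(K))$. Let $L_1$ be the fixed
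field of the resulting subgroup $H$, and put $M_1=\Nm_{L/L_1}M$. This module is a
quotient of $M_H$, so $p^{h-1}I_GM_1=0$. Lemma~\ref{norms} for $L_1$ gives
\[e_0p^h\Cl_p(L_1)\subseteq M_1,\qquad pe_0\Cl_p(L_1)\subseteq I_G\Cl_p(L_1).\]
Hence $\Cl_p(L_1)$ is annihilated by
\[p^{h-1}\cdot e_0p^h\cdot pe_0=p^{2h+2}E_p(k)^2.\]
Theorem~\ref{maingeneral} for $L_1/k$ now yields $l\leq\kappa p^{10h}$, which is
false.

Thus $r\geq n^{h/3}$, and $\Cl(K)$ contains $(\Z/p^{h+1}\Z)^r$. Finally we have
$p^{h+1}>n^{1/20}$, and $h/3\geq(\log_pn)/100$ for large $n$.
\end{proof}

\section{Abelian fields with class group of given exponent}

Theorem~\ref{maingeneral} bounds the ranks of the Galois group. For
Theorem~\ref{mainthree} it remains to bound the orders of all but three of its
cyclic factors. This follows from the classical theory of central class fields,
in the same way as Fr\"ohlich's bound of three generators.

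The narrow genus field of an abelian number field $L$ is the largest abelian
number field which contains $L$ and is unramified over $L$ at all finite primes.
The narrow central class field of $L$ is the largest extension $Z$ of $L$ which is
unramified at all finite primes and Galois over $\Q$, with $\Gal(Z/L)$ in the
center of $\Gal(Z/\Q)$.

\begin{theorem}[Fr\"ohlich {\cite[\S\S 2, 3]{Froehlich}}; see also
{\cite{Garbanati}}]
\label{central}
An abelian number field $L$ is its own narrow genus field if and only if it is a
composite of fields of prime power conductor. In this case its narrow central
class field $Z$ satisfies
\[\Gal(Z/L)\simeq\Bigl({\textstyle\bigwedge^2}G\Bigr)\Big/
\sum_\ell{\rm im}\Bigl({\textstyle\bigwedge^2}G_\ell\Bigr),\]
where $G=\Gal(L/\Q)$ and $G_\ell$ is the decomposition group of the prime number
$\ell$.
\end{theorem}

\begin{lemma}
\label{fourth}
Let $K/\Q$ be a finite abelian $p$-extension. Let $e$ be a power of $p$ which
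annihilates the $p$-part of the narrow class group of $K$, with $e\geq2$ if $p=2$.
Then $\Gal(K/\Q)$ has a subgroup generated by three elements such that the
quotient is annihilated by $e^2$.
\end{lemma}

\begin{proof}
Let $K^*$ be the narrow genus field of $K$. Its Galois group is generated by
inertia groups, so it is a $p$-group. By Theorem~\ref{central} it is the direct
product of the Galois groups of fields $K_\ell$ of $\ell$-power conductor. Each
factor is cyclic, apart from a possible extra factor of order $2$ when
$p=\ell=2$. It is therefore enough to prove the following: if four of the fields
$K_\ell$ have cyclic subfields of the same degree $f$, then $f$ divides $e^2$.

Let $L$ be the composite of these four subfields, and let $Z$ be its narrow
central class field. Then $G=\Gal(L/\Q)\simeq(\Z/f\Z)^4$ and
$\bigwedge^2G\simeq(\Z/f\Z)^6$. The group $\bigwedge^2G_\ell$ is cyclic for the
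four ramified primes and trivial for all others. By Theorem~\ref{central} the
group $\Gal(Z/L)$ has exponent $f$.

Put $\Lambda=\Gal(Z/Z\cap K)$. The maximal abelian subfield of $Z$ is $L$, so
$\Lambda$ contains $\Gal(Z/L)$. Since $LK\subseteq K^*$, the extension $ZK/K$ is
unramified at all finite primes, and its Galois group is the $p$-group $\Lambda$.
Hence $\Lambda^{\ab}$ is annihilated by $e$. The commutator subgroup of $\Lambda$
is central, so $[x,y]^e=[x^e,y]=1$ for all $x,y\in\Lambda$. Thus the exponent of
$\Lambda$ divides $e^2$, and so does $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthree}]
Put $E=E(K)$. For a prime number $p$ let $K_p$ be the maximal subfield of $K$ of
$p$-power degree. As $[K:K_p]$ is prime to $p$, the group $\Cl_p(K_p)$ embeds into
$\Cl(K)$. So Lemma~\ref{fourth} applies to $K_p$ with $e$ equal to the $p$-part of
$2E$. We obtain a subgroup of $\Gal(K_p/\Q)$ generated by three elements, whose
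quotient is annihilated by $e^2$. This quotient is trivial unless $p\mid2E$, and
its $p$-rank is at most $p^{39}E^5$ by Theorem~\ref{maingeneral}. The product of
these subgroups over all $p$ is generated by three elements, and its index in
$\Gal(K/\Q)$ is at most
\[\prod_{p\mid2E}(2E)^{2p^{39}E^5}.\qedhere\]
\end{proof}

\end{document}
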